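\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\co}{\colon\thinspace}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\UW}{UW}
\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Macroscopic scalar curvature and the Geroch conjecture]{Macroscopic scalar curvature and \\the generalized Geroch conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every Riemannian metric on the torus $T^n$, $n\ge 3$, and every $R>0$, some ball of radius $R$ in the universal cover has more than $1/20$ of the volume of the Euclidean ball of radius $R$. This is the generalized Geroch conjecture of Gromov and Guth, up to a factor that does not depend on the dimension. When balls are replaced by Gaussians, we prove the conjecture with the sharp constant, in every dimension and at every scale. Both results hold for all enlargeable manifolds.
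\end{abstract}

\maketitle

\section{Introduction}

A closed Riemannian $n$-manifold $M$ has \emph{positive macroscopic scalar curvature at scale $R$} if every ball of radius $R$ in its universal cover $\widetilde M$ has volume less than $\omega_nR^n$, where $\omega_n$ is the volume of the unit ball in $\RR^n$. The name comes from the expansion
\[
\Vol(B_r(x))=\omega_nr^n\Big(1-\frac{\Sc(x)}{6(n+2)}\,r^2+O(r^4)\Big),
\]
by which positive scalar curvature implies this condition at all small scales. The torus carries no metric of positive scalar curvature. This was conjectured by Geroch, and proved by Schoen and Yau~\cite{SY} for $n\le7$ and by Gromov and Lawson~\cite{GL80} for all $n$. The following macroscopic form of the statement goes back to Gromov~\cite{Gr86} and was named by Guth~\cite{GuMet}.

\begin{conjecture}[Generalized Geroch conjecture]\label{conj-geroch}
For every Riemannian metric on $T^n$ and every $R>0$, the universal cover contains a ball of radius $R$ and volume at least $\omega_nR^n$.
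\end{conjecture}

Chodosh and Vikman~\cite{CV} recently published a proof for $n=2$, which depends on uniformization. In higher dimensions the inequality is known in the limit $R\to\infty$, by Burago and Ivanov~\cite{BI}, and for metrics without conjugate points, by Croke~\cite{Cr}. For a general metric and a fixed radius, lower bounds of the form $\delta(n)R^n$ were found by Guth~\cite{GuHyp,Gu11}. He later showed that small balls even force the Urysohn width $\UW_{n-1}$ to be small~\cite{Gu17}. The best constant that we know in the literature was obtained by Nabutovsky~\cite{Nab}, using the method of Papasoglu~\cite{Pap}.

\begin{theorem}[Guth, Nabutovsky]\label{thm-guth}
If all balls of radius $R$ in a closed Riemannian $n$-manifold $M$ have volume less than $2R^n/n!$, then $\UW_{n-1}(M)\le 2R$.
\end{theorem}

The threshold here is below the Euclidean volume by a factor of $n^{n/2}e^{O(n)}$. The work on codimension $2$ also assumes volumes far below the Euclidean one. Alpert, Balitskiy, and Guth~\cite{ABG} added a hypothesis on filling short loops, and bounded the $1$-width of $3$-manifolds in terms of the first Betti number. Isley~\cite{Is} extended their theorem to higher dimensions, and Kumar and Sen~\cite{KS} disproved one of their conjectures for $n\ge4$. (For ordinary scalar curvature, a proof of Gromov's codimension $2$ width conjecture appears in the preprint~\cite{OA}.) Estimates with a small constant treat macroscopic curvature only when it is very large, whereas the sign of the curvature is decided at the Euclidean volume. In this paper we work at that threshold.

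Following~\cite{GL83}, but with no spin assumption, we call a closed manifold \emph{enlargeable} if for every $\eps>0$ it has an oriented cover with an $\eps$-Lipschitz map to the unit sphere $S^n$ that is constant outside a compact set and has nonzero degree. This property does not depend on the metric. It holds for tori, and for every closed oriented manifold that maps with nonzero degree to a closed manifold of nonpositive sectional curvature.

\begin{theorem}\label{thm-main}
Let $M$ be a closed enlargeable Riemannian manifold of dimension $n\ge3$. For every $R>0$ there is a point $x\in\widetilde M$ with
\[
\Vol(B_R(x))>\tfrac1{20}\,\omega_nR^n .
\]
\end{theorem}

We are not able to remove the factor $20$, so Conjecture~\ref{conj-geroch} as stated remains open. However, a factor that does not depend on $n$ disappears when the theorem is applied to high Cartesian powers of $M$. In that limit balls turn into Gaussians, and we obtain a sharp inequality.

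\begin{theorem}\label{thm-gauss}
Let $M$ be a closed enlargeable Riemannian manifold of dimension $n$. For every $\tau>0$ there is a point $x\in\widetilde M$ with
\[
G_\tau(x):=(2\pi\tau)^{-n/2}\int_{\widetilde M}e^{-d(x,y)^2/2\tau}\,dy\ \ge\ 1 .
\]
\end{theorem}

Flat tori give equality. Integration by parts shows that $G_\tau(x)$ is the mean of the ratio $\Vol(B_r(x))/\omega_nr^n$ with respect to the probability measure proportional to $r^{n+1}e^{-r^2/2\tau}\,dr$. This measure is concentrated in a window of relative width about $n^{-1/2}$ around $r=\sqrt{n\tau}$. So Theorem~\ref{thm-gauss} says that Conjecture~\ref{conj-geroch} is true at every scale once the radius is averaged over such a window. Since $G_\tau=1-\tau\Sc/6+O(\tau^2)$, the limit $\tau\to0$ recovers the fact that enlargeable manifolds carry no positive scalar curvature. The proof uses neither minimal hypersurfaces nor spinors.

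One reason for the interest in Conjecture~\ref{conj-geroch} is its consequence for the systole $\sys(M)$, the length of the shortest noncontractible loop~\cite{GuMet,GuHyp}.

\begin{corollary}\label{cor-sys}
Every closed enlargeable Riemannian manifold of dimension $n\ge3$ satisfies
\[
\Vol(M)>\tfrac1{20}\,\omega_n\big(\sys(M)/2\big)^n .
\]
For $n\ge10$, the ratio $\sys^n/\Vol$ is therefore smaller for $M$ than for the round $\mathbb{RP}^n$.
\end{corollary}

For flat tori the first inequality, without the factor $1/20$, is Minkowski's theorem on the shortest vector of a lattice.

The proof of Theorem~\ref{thm-main} has two parts. First we find a weight on a large cover of $M$ for which partitions of unity satisfy the Euclidean isoperimetric inequality, up to a small error. The model here is the proof of the isoperimetric inequality by mass transport, due to Knothe and Gromov~\cite[Appendix~I]{MS}, in the form that uses Brenier's map~\cite{Br,CNV}; see also Serre's version for positive tensors~\cite{Se}. We carry it over to a manifold by a fixed point argument. Then we apply the inequality to a partition of unity made from balls, arranged so that the unknown weight cancels. Averaging over centers with a weight other than the volume is also the strategy of~\cite{CV}, and our choice of coefficients for the balls is a form of Sinkhorn's matrix scaling~\cite{Si}.

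\section{Proof of the main results}\label{sec-proof}

Manifolds are connected, $B_r(x)$ is the open ball, and $dx$, $dy$ stand for Riemannian volume. We say that a complete Riemannian $n$-manifold $M$ is \emph{$\rho$-large} if there are a relatively compact open set $U\subset M$ and a $1$-Lipschitz map $F_0\co\overline U\to\RR^n$ such that $|F_0|>\rho$ on $\partial U$ and $F_0$ has nonzero degree over the origin. If $M$ is not orientable, the degree is taken mod $2$.

An enlargeable manifold has a $\rho$-large cover for every $\rho$. Indeed, take $\eps<1/\rho$ in the definition, let $U$ be the preimage of the open hemisphere opposite to the value at infinity, project this hemisphere to the equatorial disk, and scale by $1/\eps$. Balls in the universal cover have at least the volume of their images in any other cover. Theorem~\ref{thm-main} is therefore a consequence of the following statement.

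\begin{theorem}\label{thm-large}
Let $M$ be a complete Riemannian manifold of dimension $n\ge3$ in which every ball of radius $R$ has volume at most $\omega_nR^n/20$. Then $M$ is not $\rho$-large for $\rho=20e^nR$.
\end{theorem}

We need three lemmas. In the first two, $M$ is $\rho$-large, and $U$ and $F_0$ are as in the definition.

\begin{lemma}\label{lem-point}
Let $f_1,\dots,f_N\ge0$ be $C^1$ functions on a neighborhood of $\overline U$ with $\sum f_i\le1$. Let $q_1,\dots,q_N\ge0$ be continuous on $\overline U$ with $\int_Uq_i\le1$. Then at some point of $U$,
\begin{equation}\label{eq-point}
\sum_i|\nabla f_i|+\frac n\rho\ \ge\ n\sum_if_i\,(\omega_nq_i)^{1/n}.
\end{equation}
\end{lemma}

\begin{proof}
After increasing $q_i$ we may assume that $\int_Uq_i=1$. We will deform $F_0$ to a map $F$ such that \eqref{eq-point} holds at almost every point where $dF$ is invertible.

Let $D\subset\RR^n$ be a closed ball about the origin whose interior contains the closed $\rho$-neighborhood of $F_0(\overline U)$. Let $\mathcal K$ be the set of convex $1$-Lipschitz functions on $D$ that vanish at the origin. It is a compact convex subset of $C(D)$. Given $\varphi=(\varphi_1,\dots,\varphi_N)\in\mathcal K^N$ and $y\in\overline U$, let $F_\varphi(y)$ be the point $\xi\in D$ that minimizes
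\begin{equation}\label{eq-prox}
\frac{|\xi-F_0(y)|^2}{2\rho}+\sum_if_i(y)\varphi_i(\xi).
\end{equation}
The sum is $1$-Lipschitz in $\xi$, so $|F_\varphi-F_0|\le\rho$, and the minimum is interior. The function \eqref{eq-prox} is $(1/\rho)$-strongly convex. Hence $F_\varphi$ depends continuously on $\varphi$ in the uniform norm, and
\[
|F_\varphi(y)-F_\varphi(y')|\le|F_0(y)-F_0(y')|+\rho\sum_i|f_i(y)-f_i(y')| .
\]
In particular $F_\varphi$ is Lipschitz.

Let $\lambda$ be the uniform probability measure on the closed unit ball of $\RR^n$. For a probability measure $\nu$ on $D$, let $\mathcal B(\nu)$ be the set of minimizers in $\mathcal K$ of
\[
\psi\longmapsto\int\psi\,d\nu+\int\max_{\xi\in D}\big(\langle\xi,v\rangle-\psi(\xi)\big)\,d\lambda(v).
\]
These are the Brenier potentials from $\nu$ to $\lambda$. By Kantorovich duality~\cite[Theorem~5.10]{Vi}, for every $\psi\in\mathcal B(\nu)$ some coupling of $\nu$ and $\lambda$ is concentrated on the pairs $(\xi,v)$ with $v$ in the subdifferential $\partial\psi(\xi)$. This needs no regularity of $\nu$. It follows that
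\begin{equation}\label{eq-sub}
\nu(E)\le\lambda(\partial\psi(E))\qquad\text{for every compact }E\subset D .
\end{equation}
The functional above is convex in $\psi$ and jointly continuous in $(\psi,\nu)$. So the correspondence
\[
\varphi\longmapsto\prod_i\mathcal B\big((F_\varphi)_*(q_i\,dy)\big)
\]
on $\mathcal K^N$ has closed graph and nonempty convex values. By the Kakutani--Fan--Glicksberg theorem~\cite{Gl}, such a correspondence on a compact convex set has a fixed point. Let $\varphi$ be one, and put $F=F_\varphi$.

On $\partial U$ we have $|F-F_0|\le\rho<|F_0|$. Thus $F$ has nonzero degree over all points near the origin, and $F(U)$ has positive measure. By the area formula, $dF$ exists and is invertible on a set of positive measure, and this set meets the preimage of any null set in a null set. By Alexandrov's theorem~\cite[Theorem~14.25]{Vi}, for almost every $\xi\in D$ there are vectors $v_i$ with $|v_i|\le1$ and symmetric matrices $Q_i\ge0$ such that
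\begin{equation}\label{eq-alex}
\partial\varphi_i(\xi+h)\subset v_i+Q_ih+o(|h|)\qquad\text{as }h\to0 .
\end{equation}
We may therefore choose $y\in U$ at which $F_0$ and $F$ are differentiable, $dF$ is invertible, and \eqref{eq-alex} holds for $\xi=F(y)$. Write $dF=SO$, where $O\co T_yM\to\RR^n$ is an isometry and $S$ is symmetric and positive definite.

Apply \eqref{eq-sub} to $\varphi_i$ and the closed ball of small radius $s$ about $\xi$. The left side is at least $(q_i(y)+o(1))\,\omega_ns^n/\det S$, and the right side is at most $(\det Q_i+o(1))s^n$. So $\det(Q_iS)\ge\omega_nq_i(y)$. The eigenvalues of $Q_iS$ are nonnegative, and the inequality of arithmetic and geometric means gives
\[
\tr(Q_iS)\ge n(\omega_nq_i(y))^{1/n}.
\]
Because $F$ minimizes \eqref{eq-prox}, we have $(F_0-F)/\rho\in\sum_if_i\,\partial\varphi_i(F)$ everywhere. Expanding this to first order at $y$ with \eqref{eq-alex}, we get
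\[
\frac{dF_0-dF}{\rho}=\sum_iv_i\otimes df_i+\sum_if_i\,Q_i\,dF .
\]
Compose on the right with $O^{-1}$ and take the trace. The left side gives at most $n/\rho$, since $F_0$ is $1$-Lipschitz and $\tr S>0$. The right side gives at least $-\sum|\nabla f_i|+\sum f_i\tr(Q_iS)$. This proves \eqref{eq-point} at $y$.
\end{proof}

The point in Lemma~\ref{lem-point} depends on the functions. By duality, it can be replaced with a single measure that works for all of them.

\begin{lemma}\label{lem-weight}
There is a probability density $b\in L^{n/(n-1)}(U)$ such that
\begin{equation}\label{eq-iso}
\int\sum_i|\nabla f_i|\,b\,dy+\frac n\rho\ \ge\ n\int\sum_if_i\,(\omega_nq_i)^{1/n}\,b\,dy
\end{equation}
for all finite families of locally Lipschitz functions $f_i\ge0$ on a neighborhood of $\overline U$ with $\sum f_i\le1$, and all measurable $q_i\ge0$ with $\int_Uq_i\le1$.
\end{lemma}

\begin{proof}
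For each family as in Lemma~\ref{lem-point}, the left side of \eqref{eq-point} minus the right side is a continuous function on $\overline U$. These functions form a convex set, since we can concatenate two families after multiplying their $f_i$ by $\theta$ and $1-\theta$. By Lemma~\ref{lem-point}, this set is disjoint from the open convex cone of negative functions. The Hahn--Banach theorem gives a probability measure on $\overline U$ against which each of them has nonnegative integral.

Take $N=1$ and $f_1=1$. We see that every continuous $g\ge0$ with $\|g\|_{L^n(U)}\le1$ has integral at most $\omega_n^{-1/n}/\rho$ against this measure. So the measure has a density $b\in L^{n/(n-1)}(U)$. The general case of \eqref{eq-iso} follows by mollifying the $f_i$ and approximating the $q_i^{1/n}$ in $L^n(U)$.
\end{proof}

Next we describe the partitions of unity. If we divide indicator functions of balls by their sum, the gradient of the sum may double the left side of \eqref{eq-iso}, which would cost a factor $2^n$ in volume. The next lemma shows that this extra term is bounded by a derivative with respect to the radius. It nearly cancels when the radius is averaged over a range of relative width about $1/n$.

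Put $k=n/2$. Fix a nondecreasing, piecewise polynomial $C^1$ function $\chi_0$ that equals $0$ on $(-\infty,-1]$, is positive on $(-1,0)$, and equals $1$ on $[0,\infty)$. For small $\eta>0$ set
\[
\chi(s)=\chi_0(s/\eta),\qquad\kappa(s)=e^{ks}\chi(s),
\]
so that $\kappa'\ge k\kappa$. Let $z_1,\dots,z_N$ be $(1/r)$-Lipschitz functions on an open subset of $M$ with $\min_iz_i=0$ at every point, and let $a_1,\dots,a_N>0$. For $t\in[0,1]$ define
\[
L(y,t)=\log\sum_ia_i\,\kappa(t-z_i(y)),\qquad p_i(y,t)=a_i\,\kappa(t-z_i(y))\,e^{-L(y,t)} .
\]
Primes will denote derivatives in $t$; note that $L'\ge k$. For fixed $y$, let $T\in[0,1]$ be a random variable with density $kt^{k-1}$, and let $J$ be a random index that equals $i$ with probability $p_i(y,T)$ given $T$. Set
\[
g_i(y)=\EE\big[T\,p_i(y,T)\big],\qquad A(y)=\EE\big[T\,(L'(y,T)-k)\big].
\]
The $g_i$ are locally Lipschitz and $\sum g_i\le1$. We write $H$ for entropy, discrete or differential, and $I$ for mutual information; see~\cite{CT} for their basic properties.

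\begin{lemma}\label{lem-balls}
In this notation the following hold.
\begin{enumerate}
\item For almost every $y$, we have $r\sum_i|\nabla g_i|\le A+k\,\EE T+\dfrac{k}{2k+2}$.
\item For every $y$, we have $I(T;J)=H(J)-H(J\mid T)\le\log(1+A/k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), fix a point at which all $z_i$ are differentiable, and let $\zeta_i=r\nabla z_i$, so that $|\zeta_i|\le1$. Put $\ell_i=a_i\kappa'(t-z_i)e^{-L}\ge0$. Then
\[
\sum_i\ell_i=L',\qquad p_i'=\ell_i-L'p_i,\qquad r\nabla p_i=-\ell_i\zeta_i+p_i\sum_j\ell_j\zeta_j .
\]
Choose unit vectors $e_i$ with $\langle e_i,\nabla g_i\rangle=|\nabla g_i|$. They do not depend on $t$. The vector $P(t)=\sum p_ie_i$ satisfies $|P|\le1$ and $\sum\ell_ie_i=P'+L'P$. Therefore
\begin{align*}
r\sum_i\langle e_i,\nabla p_i\rangle&=-\sum_i\ell_i\langle e_i-P,\zeta_i\rangle\le\frac12\sum_i\ell_i\big(1+|e_i-P|^2\big)\\
&=L'-\tfrac12\big(|P|^2\big)'-\tfrac12L'|P|^2 .
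\end{align*}
Multiply by $w(t)=kt^k$ and integrate by parts over $[0,1]$. The boundary term is nonpositive and $L'\ge k$, so
\[
r\sum_i|\nabla g_i|\le\int_0^1wL'\,dt+\frac12\int_0^1(w'-kw)|P|^2\,dt .
\]
The first integral is $A+k\,\EE T$. The function $w'-kw=k^2t^{k-1}(1-t)$ is nonnegative and has integral $k/(k+1)$. This proves (1).

For (2), put $c_i=a_ie^{-kz_i}$ and $m(s)=\sum c_i\chi(s-z_i)$ for $s\in\RR$. Then $L(t)=kt+\log m(t)$ and $p_i(t)=c_i\chi(t-z_i)/m(t)$. Given $T=t$, we can generate $J$ in two steps. First choose $\Theta\in(-\infty,t]$ with density $m'/m(t)$. Then choose $J=i$ with probability $c_i\chi'(\Theta-z_i)/m'(\Theta)$. The second step does not involve $t$, and $\Theta$ is almost surely determined by $X=\log m(\Theta)$. Hence $I(T;J)\le I(T;X)$.

The ratio $m(\Theta)/m(T)$ is uniform on $(0,1)$ and independent of $T$. So $\log m(T)-X$ is a standard exponential variable independent of $T$, and $H(X\mid T)=1$. The variable $\log m(1)-X$ is nonnegative, with mean
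\[
1+\int_0^1t^k(\log m)'\,dt=1+A/k .
\]
Among nonnegative variables with a given mean, the exponential has the largest entropy. Thus $H(X)\le1+\log(1+A/k)$, which proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-large}]
Suppose that $M$ is $\rho$-large with $\rho=20e^nR$, and let $b$ be given by Lemma~\ref{lem-weight}. Its entropy $H(b)=-\int b\log b$ is finite, because $b\in L^{n/(n-1)}$ and $U$ has finite volume.

Fix $\delta>0$. Cover $\overline U$ by balls $B_\delta(x_1),\dots,B_\delta(x_N)$, and partition it into Borel sets $E_i\subset B_\delta(x_i)$. Put $b_i=\int_{E_i}b$. For $0<r\le R$ and $a\in(0,\infty)^N$, we use the construction before Lemma~\ref{lem-balls} on the union of these balls, with
\[
z_i(y)=\max\{d(x_i,y)-\delta,\,0\}/r .
\]
From now on the point $y$ is random too: let $Y$ have density $b$ and be independent of $T$, and let $\EE$ refer to the triple $(Y,T,J)$. Define
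\[
\Phi(r,a)=H(b)+\EE L(Y,T)-\sum_ib_i\log\frac{a_i}{b_i}-\log(\omega_nr^n),
\]
where terms with $b_i=0$ are zero. We estimate $\Phi_*=\inf\Phi$ from below and from above.

\smallskip
\emph{Step 1: choosing $r$ and $a$.} The function $\Phi$ is $C^1$. On $E_i$ we have $z_i=0$, and so $L\ge\log a_i$. It follows that
\[
\Phi(r,a)\ge H(b)+\sum_ib_i\log b_i-\log(\omega_nr^n).
\]
Thus $\Phi$ is bounded below, and tends to $+\infty$ as $r\to0$, uniformly in $a$. For $\eps>0$, let $(r,a)$ minimize $\Phi+\eps\sum(\log a_i)^2$. Comparison with a fixed near-minimizer of $\Phi$ shows that
\[
\Phi(r,a)\to\Phi_*\quad\text{and}\quad\eps\sum(\log a_i)^2\to0\qquad\text{as }\eps\to0 .
\]
Let $\mu_i$ be the probability that $J=i$. Stationarity in $a_i$ reads $\mu_i-b_i=-2\eps\log a_i$. Hence $\mu_i\to b_i$ and $\sum(\mu_i-b_i)\log a_i\to0$, so that
\begin{equation}\label{eq-marg}
H(b)+\EE L-\sum_i\mu_i\log\frac{a_i}{\mu_i}=\Phi_*+\log(\omega_nr^n)+o(1).
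\end{equation}
Here and below $o(1)$ refers to $\eps\to0$.

Minimality in $r\in(0,R]$ gives $\partial_r\Phi\le0$, that is, $\EE[r\partial_rL]\le n$. In the notation of the proof of Lemma~\ref{lem-balls},
\[
r\partial_rL=\sum_i\ell_iz_i=k\sum_ip_iz_i+\sum_i\frac{c_i\chi'(t-z_i)}{m(t)}\,z_i\ \ge\ k\sum_ip_iz_i+t(L'-k),
\]
because $z_i\ge t$ whenever $\chi'(t-z_i)\ne0$. Therefore
\begin{equation}\label{eq-growth}
\EE A(Y)+k\,\EE z_J(Y)\le n .
\end{equation}

\smallskip
\emph{Step 2: the lower bound.} Put $\Delta=k\,\EE[T-z_J(Y)]$. By Lemma~\ref{lem-balls}(1) and \eqref{eq-growth},
\begin{equation}\label{eq-per}
r\int\sum_i|\nabla g_i|\,b\,dy\le n+\Delta+\frac n{2n+4}.
\end{equation}
Let $q_i$ be the conditional density of $Y$ given $J=i$, with $q_i=0$ if $\mu_i=0$. Let $h=-\EE\log q_J(Y)$. By Bayes' rule,
\[
h=H(b)+\sum_i\mu_i\log\mu_i+H(J\mid Y).
\]
Since $z_J\ge0$, inequality \eqref{eq-growth} gives $\EE A\le n=2k$. So Lemma~\ref{lem-balls}(2) and the concavity of the logarithm give $H(J\mid Y)\le H(J\mid Y,T)+\log3$. From the formula for $p_i$,
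\[
H(J\mid Y,T)=-\EE\log p_J=\EE L-\sum_i\mu_i\log a_i-\Delta-\EE\log\chi(T-z_J).
\]
The density of $T$ is at most $k$, so the last term contributes at most $CN\eta$, where $C=k\int_{-1}^0|\log\chi_0|<\infty$. Together with \eqref{eq-marg}, these estimates yield
\begin{equation}\label{eq-ent}
h\le\Phi_*+\log(\omega_nr^n)-\Delta+\log3+CN\eta+o(1).
\end{equation}

Now apply \eqref{eq-iso} to the functions $g_i$ and $q_i$. Using $s\ge1+\log s$ and $n\,\EE\log T=-n/k=-2$, we get
\[
r\int\sum_i|\nabla g_i|\,b\,dy+\frac{nr}\rho\ \ge\ n\,\EE\Big[T\big(\omega_nr^nq_J(Y)\big)^{1/n}\Big]\ \ge\ n-2+\log(\omega_nr^n)-h .
\]
When we substitute \eqref{eq-per} and \eqref{eq-ent}, the terms $n$ and $\Delta$ cancel. Letting $\eps\to0$, we obtain
\begin{equation}\label{eq-lower}
\Phi_*\ge-2-\log3-\frac n{2n+4}-\frac{nR}\rho-CN\eta .
\end{equation}

\smallskip
\emph{Step 3: smaller balls.} We have not used the volume hypothesis so far. Put $V=\omega_nR^n/20$, and consider the mean volume
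\[
W(s)=\int\Vol(B_{sR}(y))\,b(y)\,dy .
\]
It is continuous and nondecreasing, with $W(0)=0$ and $W(1)\le V$. We claim that
\begin{equation}\label{eq-decay}
W(s)\le V\big(e^{-n(1-s)}+R/\rho\big)\qquad\text{for }0\le s\le1 .
\end{equation}
Let $\psi$ be a smooth nonincreasing function that equals $1$ near $0$ and vanishes on $[1,\infty)$. For $x\in M$ put
\[
f_x=V^{-1}\psi\big(d(x,\cdot)/R\big),\qquad q_x=(\omega_nR^n)^{-1}\mathbf 1_{B_R(x)} .
\]
By hypothesis $\int f_x(y)\,dx\le1$ for all $y$, and $\int q_x\le1$ for all $x$. Approximate the integral over $x$ by Riemann sums, multiplied by factors tending to $1$ so that they stay at most $1$ near $\overline U$. Apply \eqref{eq-iso} to them, pass to the limit, and multiply by $VR$. The result is
\[
\int|\psi'|\,dW+\frac{nVR}\rho\ \ge\ n\int\psi\,dW=n\int|\psi'|\,W\,ds .
\]
Here $|\psi'|$ can be any smooth probability density with compact support in $(0,1)$. So $e^{-ns}(W(s)-VR/\rho)$ is nondecreasing on $[0,1]$, and \eqref{eq-decay} follows.

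\smallskip
\emph{Step 4: the upper bound.} We evaluate $\Phi$ at $r=R$ and $a_i=b_i$, as a decreasing limit if some $b_i$ vanish. For $x\in E_i$ we have $z_i(y)\ge(d(x,y)-2\delta)/R$. Since $\kappa$ is nondecreasing,
\[
e^{L(y,t)}\le\int\kappa\Big(t+\frac{2\delta-d(x,y)}R\Big)\,b(x)\,dx .
\]
For each $t$, Jensen's inequality gives
\[
H(b)+\int L(y,t)\,b\,dy\le\log\int_Ue^{L(y,t)}\,dy\le\log\int_0^{t+2\delta/R+\eta}e^{k(t+2\delta/R-s)}\,dW(s).
\]
Averaging over $t=T$ bounds $\Phi_*+\log(\omega_nR^n)$ from above. The function $W$ does not depend on $\delta$ or $\eta$. We compare with \eqref{eq-lower}, and let first $\eta\to0$ and then $\delta\to0$. By monotone convergence,
\begin{equation}\label{eq-both}
-2-\log3-\frac n{2n+4}-\frac{nR}\rho\ \le\ \EE\log\int_0^Te^{k(T-s)}\,dW(s)-\log(\omega_nR^n).
\end{equation}
By \eqref{eq-decay} and $n=2k$,
\[
\int_0^te^{k(t-s)}\,dW(s)=W(t)+k\int_0^te^{k(t-s)}W(s)\,ds\le2Ve^{-n(1-t)}\big(1+e^nR/\rho\big).
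\]
Also $n\,\EE[1-T]=2n/(n+2)$. So the right side of \eqref{eq-both} is at most $-\log10-2n/(n+2)+e^nR/\rho$. Rearranging, and using $n\ge3$ and $\rho=20e^nR$, we find
\[
\log\frac{10}3\le\frac{n+8}{2n+4}+(n+e^n)\frac R\rho\le1.1+0.1 .
\]
But $\log(10/3)>1.2$. This contradiction proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-gauss}]
Volumes in $\widetilde M$ grow at most exponentially, so $G_\tau$ is finite and continuous. It is invariant under deck transformations. If the theorem fails, then $G_\tau\le1-\eps$ everywhere for some $\eps>0$.

Consider the Riemannian product of $j\ge3$ copies of $\widetilde M$. Let $m=nj$ be its dimension, and let $R=\sqrt{m\tau}$. Squared distances add in a product, so at every point $x$ of the product
\[
\Vol(B_R(x))\le e^{R^2/2\tau}\int e^{-d(x,y)^2/2\tau}\,dy\le(2\pi e\tau)^{m/2}(1-\eps)^j .
\]
By Stirling's formula, $(2\pi e\tau)^{m/2}\le2\sqrt m\,\omega_mR^m$. Choose $j$ with $40\sqrt{nj}\,(1-\eps)^j\le1$. Then all balls of radius $R$ in the product have volume at most $\omega_mR^m/20$, and the same holds in the $j$th power of any cover of $M$. A product of $\rho$-large oriented manifolds is $\rho$-large, as the product of the maps $F_0$ shows. Since $M$ has such covers for every $\rho$, this contradicts Theorem~\ref{thm-large}.
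\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-sys}]
An open ball of radius $\sys(M)/2$ in $\widetilde M$ projects injectively to $M$, so the first statement follows from Theorem~\ref{thm-main}. For the round $\mathbb{RP}^n$,
\[
\frac{\Vol}{\sys^n}=\frac{\omega_n}{\pi^n}\cdot\frac{\sqrt\pi\,\Gamma(\frac n2+1)}{\Gamma(\frac{n+1}2)}\le\frac{\omega_n}{\pi^n}\sqrt{\frac{\pi(n+1)}2},
\]
and this is less than $2^{-n}\omega_n/20$ when $n\ge10$.
\end{proof}

\begin{remark}\label{rem-complete}
The same product argument gives a version of Theorem~\ref{thm-large} with the sharp threshold and with no group action. If a complete $n$-manifold satisfies $G_\tau\le1-\eps$ at every point, the integral being taken over the manifold itself, then it is not $C(n,\eps)\sqrt\tau$-large. Round spheres of large radius show that $C(n,\eps)$ must tend to infinity as $\eps\to0$.
\end{remark}

\begin{remark}\label{rem-constant}
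For enlargeable manifolds we may let $\rho\to\infty$. The proof then gives balls of volume at least $\frac16e^{-(n+8)/(2n+4)}\omega_nR^n$. In high dimensions this exceeds $\omega_nR^n/10$.
\end{remark}

\section{Open questions}

The first question is whether the factor $20$ can be removed, which would prove Conjecture~\ref{conj-geroch}. Lemma~\ref{lem-weight} has the Euclidean constant, so the whole loss comes from the second half of the argument. There we average over the radius and use the profile $e^{ks}$ in order to obtain Lemma~\ref{lem-balls}(1). The resulting partition of unity is not extremal even in $\RR^n$. A narrower range of radii would reduce this loss, but it would increase the error term in that lemma. We also do not know the equality case of Theorem~\ref{thm-gauss}, since it is not visible after passing to products.

\begin{question}
Suppose that a closed enlargeable manifold satisfies $G_\tau\le1$ everywhere on its universal cover, for one value of $\tau$. Must it be flat?
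\end{question}

A bound on $\UW_{n-1}$ prevents a manifold from being very large in our sense (see~\cite{Gr88}). So Theorem~\ref{thm-large} improves the hypothesis of Theorem~\ref{thm-guth} in high dimensions, but has a weaker conclusion. Largeness enters our proof only in Lemma~\ref{lem-point}, where the transport maps need a Euclidean target of the same dimension as $M$. We expect that the stronger conclusion holds too.

\begin{conjecture}\label{conj-width}
There are an absolute constant $c>0$ and dimensional constants $C_n$ such that a closed Riemannian $n$-manifold whose unit balls all have volume at most $c\,\omega_n$ satisfies $\UW_{n-1}\le C_n$.
\end{conjecture}

One may ask the same with the sharp hypothesis $G_1\le1-\eps$ of Remark~\ref{rem-complete}, allowing the bound to depend on $\eps$. In neither form can $\UW_{n-1}$ be replaced by $\UW_{n-2}$, as the example of a thin neighborhood of a large disk in~\cite{ABG} shows.

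\end{document}
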